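\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Cocycle transference, de Leeuw restriction and QWEP]{Cocycle transference of $L_p$-Fourier multipliers, de Leeuw's restriction problem and the QWEP condition}
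\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wang, Xia and Yao transferred completely bounded $L_p$-Fourier multipliers along a cocycle $G\times X\to H$, assuming that $H$ is discrete and that $L_\infty(X)\rtimes G$ is QWEP. We extend their theorem to groups $H$ with small almost invariant neighbourhoods, and we show that neither assumption can be dropped for any $1<p<\infty$ with $p\neq2$. Among connected unimodular Lie groups $H$, the theorem holds exactly for the amenable ones. The reason is that finitely supported Herz--Schur multipliers on a discrete subgroup extend, almost isometrically, to $L_p$-Fourier multipliers on $H$. In particular, de Leeuw's restriction theorem fails for $SL_n(\Z)\subset SL_n(\mathbb R)$. We also characterize QWEP by Schur multipliers on $S_p$, which gives counterexamples with $H=\Z$. In contrast, the noncommutative Jodeit theorem holds for every lattice, hyperlinear or not.
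\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The work of Cowling and Haagerup \cite{CH,Ha} on weak amenability rests on moving Fourier multipliers between a lattice and its ambient group. Jolissaint \cite{Jol} placed these operations in the setting of cocycles over probability measure-preserving actions. On group von Neumann algebras they never increase the completely bounded norm, essentially because completely bounded Fourier multipliers and Herz--Schur multipliers coincide there \cite{BF}.

For $1<p<\infty$ the commutative models are de Leeuw's restriction theorem \cite{dL} and Jodeit's extension theorem \cite{Jod}. Caspers, Parcet, Perrin and Ricard \cite{CPPR} proved a noncommutative restriction theorem in the presence of small almost invariant neighbourhoods. Caspers, Janssens, Krishnaswamy-Usha and Miaskiwskyi \cite{CJKM} obtained a local version, with a constant depending on the support of the symbol. Fourier and Herz--Schur multipliers have the same completely bounded $L_p$-norm on amenable groups \cite{NR,CS}, and they are locally comparable more generally \cite{PRS}. Recently Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW} showed that the two classes differ on free groups, and Arhancet \cite{Ar} quantified the gap.

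Throughout, groups are locally compact, second countable and unimodular. For a bounded symbol $m$ on $H$, we write $\norm{m}_{\F_p(H)}$ for the completely bounded norm of the Fourier multiplier $T_m$ on $L_p(\LL(H))$. If $\Gamma$ is discrete, $\norm{m}_{\HS_p(\Gamma)}$ denotes the completely bounded norm of the Schur multiplier $(s,t)\mapsto m(st^{-1})$ on the Schatten class $S_p(\ell_2(\Gamma))$. Let $G$ act on a standard probability space $(X,\mu)$, preserving $\mu$, and let $\alpha:G\times X\to H$ be a Borel cocycle, so that $\alpha(g_1g_2,x)=\alpha(g_1,g_2x)\alpha(g_2,x)$. For $m\in C_b(H)$ put
\[
\widetilde m(g)=\int_X m(\alpha(g,x))\dd\mu(x).
\]
The main theorem of Wang, Xia and Yao \cite{WXY} states that
\begin{equation}\label{eq:T}
\norm{\widetilde m}_{\F_p(G)}\le\norm{m}_{\F_p(H)}
\end{equation}
when $H$ is discrete and $L_\infty(X)\rtimes G$ is QWEP. They ask whether discreteness is needed, and point out the link with de Leeuw's restriction problem.

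One would like \eqref{eq:T} to hold with neither hypothesis, as it does for $p=\infty$. We show that this is false for every $1<p<\infty$ with $p\ne2$, and we describe what each hypothesis is needed for. The results fall into four groups.

\subsection*{Transference to non-discrete groups}
We say that $H$ has \emph{small almost invariant neighbourhoods} (SAIN) if there are unit vectors $\zeta_n\in L_2(H)$, with supports shrinking to $\{e\}$, such that $\norm{\zeta_n(h^{-1}\cdot h)-\zeta_n}_2\to0$ for each $h\in H$. This is a form of the condition used in \cite{CPPR}. It holds for discrete groups, for groups with a basis of conjugation-invariant neighbourhoods of $e$, for amenable groups, and for products of these.

\begin{theorem}\label{thm:SAIN}
Let $1<p<\infty$. If $H$ has SAIN and $L_\infty(X)\rtimes G$ is QWEP, then \eqref{eq:T} holds for every Borel cocycle $\alpha:G\times X\to H$ and every $m\in C_b(H)$.
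\end{theorem}

\subsection*{De Leeuw's restriction problem}
When $X$ is a point and $\alpha$ is the inclusion of a discrete subgroup, \eqref{eq:T} is the restriction inequality. Our central result computes the best possible bound for the restriction of a multiplier from a Lie group. It is the Herz--Schur norm, rather than the Fourier multiplier norm.

\begin{theorem}\label{thm:ext}
Let $1<p<\infty$ and let $\Gamma$ be a discrete subgroup of a connected unimodular Lie group $H$. For every finitely supported $m:\Gamma\to\mathbb C$,
\[
\inf\big\{\norm{m'}_{\F_p(H)}:\ m'\in C_c(H),\ m'|_\Gamma=m\big\}=\norm{m}_{\HS_p(\Gamma)}.
\]
The same holds for every unimodular $H$ such that $\LL(H)$ is injective and $H$ has a closed cocompact amenable subgroup.
\end{theorem}

The inequality ``$\ge$'' is known \cite{CS,LS}; the new part is the construction of the extension. Combined with the free group examples of \cite{GPPW,Ar}, it settles the restriction problem for discrete subgroups of connected unimodular Lie groups.

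\begin{corollary}\label{cor:deLeeuw}
Let $1<p<\infty$, $p\ne2$, and let $\Gamma$ be a discrete subgroup of a connected unimodular Lie group $H$.
\begin{enumerate}
\item If $\Gamma$ is amenable, then $\norm{m|_\Gamma}_{\F_p(\Gamma)}\le\norm{m}_{\F_p(H)}$ for all $m\in C_b(H)$.
\item If $\Gamma$ is not amenable, there is $m\in C_0(H)$ such that $T_m$ is completely bounded on $L_p(\LL(H))$ while $T_{m|_\Gamma}$ is not even bounded on $L_p(\LL(\Gamma))$.
\end{enumerate}
\end{corollary}

Part (1) is known and is stated for comparison. Part (2) applies to $SL_n(\Z)\subset SL_n(\mathbb R)$ for all $n\ge2$. It also shows that Theorem~\ref{thm:SAIN} is optimal among connected Lie groups.

\begin{corollary}\label{cor:dichotomy}
Let $1<p<\infty$, $p\neq2$, and let $H$ be a connected unimodular Lie group. Then \eqref{eq:T} holds for all $(G,X,\alpha,m)$ with $L_\infty(X)\rtimes G$ QWEP if and only if $H$ is amenable. If $H$ is not amenable, it fails up to every constant.
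\end{corollary}

\subsection*{The QWEP condition}
In \cite{WXY} the QWEP hypothesis enters through Junge's theorem that completely bounded maps on $L_p$ can be tensored with the identity of a QWEP algebra. Whether this remains true for arbitrary algebras is a question recorded in \cite[Section 1.1]{LS}. Zeng \cite{Ze} recently used Junge's theorem to formulate a multiplier obstruction to QWEP. We prove a converse to Junge's theorem.

\begin{theorem}\label{thm:QWEP}
Let $1<p<\infty$, $p\neq2$, and let $\MM$ be a von Neumann algebra with a faithful normal tracial state. Let $\MM^{\otimes\infty}$ be its infinite tracial tensor power. The following are equivalent.
\begin{enumerate}
\item $\MM$ is QWEP.
\item For every finite set $I$ and every Schur multiplier $S_\psi$ on $S_p(\mathbb C^I)$, the norm of $S_\psi\otimes\id$ on $L_p(\Mat_I\otimes\MM)$ is at most $\norm{S_\psi}_{\cb}$.
\item Every completely bounded Fourier multiplier on $L_p(\T)$ is bounded on $L_p(\T;L_p(\MM^{\otimes\infty}))$.
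\end{enumerate}
\end{theorem}

Non-QWEP tracial algebras exist by \cite{MIP}, so the question above has a negative answer. For groups we obtain the following.

\begin{corollary}\label{cor:hyperlinear}
Let $1<p<\infty$, $p\ne2$, and let $\Gamma$ be a countable group. Put $G=\big(\bigoplus_{\mathbb N}\Gamma\big)\times\Z$, let $X$ be a point, and let $\alpha:G\to\Z$ be the projection. Then \eqref{eq:T} holds for all $m$ if and only if $\Gamma$ is hyperlinear. If $\Gamma$ is not hyperlinear, there is $m$ with $\norm m_{\F_p(\Z)}<\infty$ such that $T_{\widetilde m}$ is unbounded on $L_p(\LL(G))$.
\end{corollary}

Non-hyperlinear groups exist by the work of Alekseev, Liu and Thom \cite{ALT}. Hence QWEP cannot be removed from the theorem of \cite{WXY}, even for $H=\Z$.

\subsection*{Noncommutative Jodeit theorem}
For a lattice $\Gamma\subset G$, take $X=G/\Gamma$, a Borel section $\sigma:X\to G$, and $\alpha(g,x)=\sigma(gx)^{-1}g\sigma(x)$. In \cite{WXY}, inequality \eqref{eq:T} is obtained for this cocycle when $\Gamma$ is hyperlinear. In this case the hypothesis turns out to be unnecessary.

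\begin{proposition}\label{prop:Jodeit}
For every lattice $\Gamma\subset G$, every $1<p<\infty$ and every $m\in\ell_\infty(\Gamma)$, we have $\norm{\widetilde m}_{\F_p(G)}\le\norm m_{\F_p(\Gamma)}$.
\end{proposition}

We do not treat non-unimodular groups. We also do not decide whether the $L_p$-weak amenability constant of \cite{WXY} is a measure equivalence invariant without QWEP, or whether it is the same for a group and its lattices. Corollary~\ref{cor:deLeeuw}(2) and the negative part of Corollary~\ref{cor:dichotomy} use a result from the preprint \cite{Ar}, stated as \eqref{eq:free} below. Theorems~\ref{thm:SAIN}, \ref{thm:ext} and~\ref{thm:QWEP} do not depend on \cite{ALT,Ar,GPPW}.

\section{Preliminary results and definitions}

\subsection{Noncommutative $L_p$-spaces and QWEP}
We refer to \cite{PX} for noncommutative $L_p$-spaces. We write $p'$ for the conjugate exponent and $\langle x,y\rangle=\tau(xy^*)$. The completely bounded norm of a map $T$ on $L_p(\NN)$ is the supremum over $r$ of the norms of $\id\otimes T$ on $L_p(\Mat_r\otimes\NN)$. The spaces $L_q$ are uniformly convex for $1<q<\infty$, and
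\begin{equation}\label{eq:McCarthy}
\norm a_q^q+\norm b_q^q\le\norm{a+b}_q^q\qquad(a,b\ge0,\ 1\le q<\infty).
\end{equation}
The Mazur map $v|y|\mapsto v|y|^{2/q}$ from the unit ball of $L_2$ to that of $L_q$ is uniformly continuous, with a modulus depending only on $q$ \cite{Ri}.

A $C^*$-algebra is QWEP if it is a quotient of a $C^*$-algebra with the weak expectation property. Injective von Neumann algebras are QWEP. The property passes to quotients, $\ell_\infty$-products, opposite algebras, weak* closures, ranges of conditional expectations, von Neumann tensor products and increasing unions. For a countable group, $\LL(\Gamma)$ is QWEP if and only if $\Gamma$ is hyperlinear. See \cite{Ki,Oz} for these facts. As in \cite{WXY}, we use Junge's theorem \cite{Ju} (see also \cite[Section 1.1]{LS}): if $\MM$ is semifinite and QWEP, then
\begin{equation}\label{eq:Junge}
\norm{\id_\MM\otimes T}_{\cb(L_p(\MM\vt\NN))}\le\norm T_{\cb(L_p(\NN))}.
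\end{equation}

\subsection{Fourier and Schur multipliers}
The algebra $\LL(H)$ carries the Plancherel trace $\tau$, and $f\mapsto\lambda(f)$ identifies $L_2(H)$ with $L_2(\LL(H))$. Under this identification $T_m$ is multiplication by $m$. The norm $\norm\cdot_{\F_p(H)}$ can be computed by testing $\langle T_m\lambda(f),\lambda(f')\rangle$ on matrices with entries in $C_c(H)*C_c(H)$. It is therefore lower semicontinuous under bounded pointwise convergence. It is also translation invariant.

We write $A(H)$ and $B(H)$ for the Fourier and Fourier--Stieltjes algebras. If $\theta\in B(H)$, then $T_\theta$ has completely bounded norm at most $\norm\theta_B$ on every $L_q$. Interpolation with $L_2$ gives
\begin{equation}\label{eq:interp}
\norm\theta_{\F_p(H)}\le\norm\theta_B^{1-\vartheta}\norm\theta_\infty^{\vartheta},\qquad\vartheta=2\min(1/p,1/p').
\end{equation}
Put $\beta_h(a)=\lambda_ha\lambda_h^*$ and $\theta^h(g)=\theta(h^{-1}gh)$, so that $\beta_hT_\theta=T_{\theta^h}\beta_h$.

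Let $\Gamma\subset H$ be discrete and $m\in C_b(H)$. By \cite[Theorem 4.2]{CS} and \cite[Theorem 1.19]{LS},
\begin{equation}\label{eq:FS}
\norm{m|_\Gamma}_{\HS_p(\Gamma)}\le\norm m_{\F_p(H)}.
\end{equation}
Applied to translates of $m$, this gives $\norm m_\infty\le\norm m_{\F_p(H)}$. If $\Gamma$ is amenable, then $\norm\cdot_{\HS_p(\Gamma)}=\norm\cdot_{\F_p(\Gamma)}$ \cite{NR}. For the free group $\mathbb F_2$ we use the following finitely supported form \cite[Theorem 1.2]{Ar} of the counterexample in \cite{GPPW}. If $1<p<\infty$, $p\ne2$, and $a_N(s)=\mathrm i^{|s|}\mathbf 1_{|s|\le N}$, then
\begin{equation}\label{eq:free}
\sup_N\norm{a_N}_{\HS_p(\mathbb F_2)}<\infty,\qquad
\norm{T_{a_N}}_{L_p(\LL(\mathbb F_2))\to L_p(\LL(\mathbb F_2))}\ge c_pN^{|1-2/p|}
\end{equation}
for some $c_p>0$ and all large $N$.

\section{Transference via cocycles and almost invariant neighbourhoods}\label{sec:SAIN}

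In this section we prove Theorem~\ref{thm:SAIN}. The homomorphism $\iota$ below is that of \cite{WXY}. It does not preserve the trace when $H$ is not discrete. We correct this with powers of an almost invariant vector, an idea taken from \cite{CPPR}.

Represent $\MM=L_\infty(X)\rtimes G$ on $L_2(X)\otimes L_2(G)$. It is generated by $L_\infty(X)$ and the unitaries $u_g=\rho_g\otimes\lambda_g$, where $\rho$ is the Koopman representation. Its trace is normalized so that
\[
L_2(\MM\vt\LL(H))=L_2(G\times X;L_2(\LL(H))),
\]
where the kernel $K$ corresponds to $\int(u_g\otimes1)K(g,\cdot)\dd g$. Let $w_g\in L_\infty(X)\vt\LL(H)$ be the function $x\mapsto\lambda_{\alpha(g,x)}$. By the cocycle identity, $g\mapsto(u_g\otimes1)w_g$ is a unitary representation, and it is the tensor product of $\lambda$ with another representation. By Fell's absorption principle it extends to a normal $*$-homomorphism $\iota:\LL(G)\to\MM\vt\LL(H)$.

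Call a unit vector $y=v|y|\in L_2(\LL(H))$ \emph{regular} if $|y|$ is bounded, and bounded below on its support. For such $y$ set
\[
a_q=v|y|^{1/q},\qquad b_q=|y|^{1/q},\qquad J_q(x)=(1\otimes a_q)\,\iota(x)\,(1\otimes b_q).
\]
Both $a_q$ and $b_q$ have norm one in $L_{2q}$.

\begin{lemma}\label{lem:J}
The map $J_q:L_q(\LL(G))\to L_q(\MM\vt\LL(H))$ is completely contractive. If $\MM$ is QWEP and $\norm m_{\F_p(H)}<\infty$, then the function
\[
m_y(h)=\langle T_m(a_p\lambda_hb_p),a_{p'}\lambda_hb_{p'}\rangle
\]
satisfies $\norm{m_y}_\infty\le\norm m_{\F_p(H)}$ and $\norm{\widetilde{m_y}}_{\F_p(G)}\le\norm m_{\F_p(H)}$.
\end{lemma}

\begin{proof}
Let $f\in C_c(G)$ and $b\in L_2(\LL(H))\cap\LL(H)$. The kernel of $\iota(\lambda(f))(1\otimes b)$ is $f(g)\lambda_{\alpha(g,x)}b$. By density, it follows that
\[
\norm{\iota(x)(1\otimes b)}_2=\norm{(1\otimes b)\iota(x)}_2=\norm x_2\norm b_2
\]
for all $x\in L_2(\LL(G))\cap\LL(G)$, and likewise with matrix coefficients. Now consider the analytic family $x\mapsto(1\otimes v|y|^z)\iota(x)(1\otimes|y|^z)$. For $\operatorname{Re}z=0$ it is completely contractive on $L_\infty$. For $\operatorname{Re}z=1$ it is completely contractive on $L_1$: write $x=x_1x_2$ with $\norm x_1=\norm{x_1}_2\norm{x_2}_2$ and use H\"older's inequality. Stein interpolation proves the first claim.

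For $f\in C_c(G)*C_c(G)$, the element $J_q(\lambda(f))$ lies in $L_2\cap L_q$ and has kernel $f(g)a_q\lambda_{\alpha(g,x)}b_q$. Therefore
\[
\big\langle(\id\otimes T_m)J_p(\lambda(f)),J_{p'}(\lambda(f'))\big\rangle=\int_G\widetilde{m_y}(g)f(g)\overline{f'(g)}\dd g.
\]
Thus $T_{\widetilde{m_y}}=J_{p'}^*(\id\otimes T_m)J_p$, and \eqref{eq:Junge} applies. The bound on $\norm{m_y}_\infty$ is H\"older's inequality.
\end{proof}

Suppose that $H$ has SAIN. Truncating the spectrum of $|\lambda(\zeta_n)|$ and normalizing, we find regular vectors $y_n=v_n|y_n|$ with $\norm{y_n-\lambda(\zeta_n)}_2\to0$. Put $d_{q,n}=v_n|y_n|^{2/q}$. Then $\norm{d_{q,n}}_q=1$ and $\langle d_{p,n},d_{p',n}\rangle=1$.

\begin{lemma}\label{lem:conc}
For every $\theta\in A(H)$, we have $\norm{T_\theta d_{p,n}-\theta(e)d_{p,n}}_p\to0$.
\end{lemma}

\begin{proof}
By linearity we may assume that $\theta$ is positive definite and $\theta(e)=1$. The functions
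\[
F_n(z)=\tau\big(T_\theta(v_n|y_n|^{2z})\,|y_n|^{2-2z}v_n^*\big)
\]
are analytic and bounded by $1$ on the strip $0<\operatorname{Re}z<1$. Moreover $F_n(1/2)=\int\theta|\zeta_n|^2+o(1)\to1$. By Montel's theorem and the maximum principle, $F_n(1/p)\to1$. Pairing with $d_{p',n}$ then gives $\norm{T_\theta d_{p,n}+d_{p,n}}_p\to2$. Uniform convexity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SAIN}]
We may assume $\norm m_{\F_p(H)}<\infty$. For a probability density $\kappa\in C_c(H)$ we have $\norm{\kappa*m}_{\F_p(H)}\le\norm m_{\F_p(H)}$. Also $\kappa*m\to m$ boundedly and pointwise as $\supp\kappa$ shrinks to $\{e\}$. On each compact set, $\kappa*m$ agrees with a convolution of two $L_2$-functions. By lower semicontinuity we may therefore assume that $m$ belongs locally to $A(H)$.

Fix $h\in H$, and let $a_{q,n},b_{q,n}$ be associated with $y_n$. Since $\norm{\beta_{h^{-1}}(y_n)-y_n}_2\to0$, uniform continuity of the Mazur map gives $\norm{\beta_{h^{-1}}(a_{q,n})-a_{q,n}}_{2q}\to0$. Hence
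\[
\norm{a_{q,n}\lambda_hb_{q,n}-\lambda_hd_{q,n}}_q\to0\qquad(q=p,p').
\]
With $m'=m(h\,\cdot)$, we get $m_{y_n}(h)=\langle T_{m'}d_{p,n},d_{p',n}\rangle+o(1)$. Choose $\chi\in A(H)\cap C_c(H)$ with $\chi(e)=1$. Lemma~\ref{lem:conc}, applied to $\chi$ and then to $m'\chi\in A(H)$, shows that
\[
T_{m'}d_{p,n}=T_{m'\chi}d_{p,n}+o(1)=m(h)d_{p,n}+o(1)\quad\text{in }L_p.
\]
So $m_{y_n}\to m$ boundedly and pointwise, and then $\widetilde{m_{y_n}}\to\widetilde m$ in the same sense. Lemma~\ref{lem:J} and lower semicontinuity give \eqref{eq:T}.
\end{proof}

\section{Extension of Schur multipliers from discrete subgroups}\label{sec:ext}

In this section we prove Theorem~\ref{thm:ext}. Write $\LL=\LL(H)$. We assume that $\LL$ is injective and that $P\subset H$ is a closed amenable subgroup with $Z=H/P$ compact. Connected Lie groups satisfy both assumptions. The first is \cite[Corollary 6.9]{Co}. For the second, let $KAN$ be an Iwasawa decomposition of the adjoint group of $H/\operatorname{Rad}(H)$, and take for $P$ the preimage of $AN$, which is solvable.

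We will extend $m$ by placing a very narrow bump at each point of its support. The resulting multiplier approximately factors through the Schur multiplier of $m$. The factorization is modelled on those of \cite{NR} for amenable groups and of \cite{GP} for amenable actions. It needs an almost equivariant partition of unity, which we construct inside $\LL$.

Throughout the section, $x$ denotes an element of $L_q(\Mat_r\otimes\LL)$. Elements of $\LL$ and maps on $\LL$ are amplified in the obvious way, and all estimates are uniform in $r$.

\subsection{Symbols with small support}
Let $\PP$ be the set of nonnegative positive definite functions $\varphi\in C_c(H)$ with $\varphi(e)=1$. They take values in $[0,1]$ and have norm one in $A(H)$, and they exist with arbitrarily small supports. For $\varphi\in\PP$, the map $T_\varphi$ is unital and completely positive.

\begin{lemma}\label{lem:flat}
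Let $C\subset H$ be compact, $U$ a neighbourhood of $e$, and $\delta>0$. There is $\varphi\in\PP$ such that $\supp\varphi^h\subset U$ and $\norm{\varphi^h-\varphi}_\infty\le\delta$ for all $h\in C\cup\{e\}$.
\end{lemma}

\begin{proof}
Assume $e\in C$ and fix $N\ge2/\delta$. Choose $\varphi_1,\dots,\varphi_N\in\PP$ successively, so that the compact set $S_j=\bigcup_{h\in C}\supp\varphi_j^h$ lies in the following neighbourhood of $e$:
\[
U\cap\{g:\ \varphi_i^h(g)\ge1-1/N\text{ for all }h\in C,\ i<j\}.
\]
Fix $h\in C$ and $g\in\bigcup_jS_j$, and let $j$ be the largest index with $g\in S_j$. Then $|\varphi_i^h(g)-\varphi_i(g)|$ vanishes for $i>j$, is at most $1$ for $i=j$, and is at most $1/N$ for $i<j$. Hence $\varphi=N^{-1}\sum_i\varphi_i$ has the required properties.
\end{proof}

For a probability density $\kappa\in A(H)\cap C_c(H)$ and $a\in\LL$, put $\beta_\kappa(a)=\int\kappa(k)\beta_k(a)\dd k$.

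\begin{lemma}\label{lem:thin}
Let $\kappa$ be as above, $\psi\in A(H)$, $\theta\in B(H)$ and $\delta>0$. There is a neighbourhood $V$ of $e$ such that the following hold for all $\varphi\in\PP$ supported in $V$, all $a\in\LL$ and all $1\le q\le\infty$, with $y=T_\varphi x$:
\begin{enumerate}
\item $\norm{(\theta-\theta(e))\varphi}_A\le\delta$;
\item $\norm{y\beta_\kappa(a)-\beta_\kappa(a)y}_q\le\delta\norm a\norm x_q$;
\item $\norm{T_\psi(ay)-T_\psi(a)y}_q\le\delta\norm a\norm x_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\chi\in A(H)$ equal to $1$ near $e$. Points are sets of spectral synthesis for $A(H)$ \cite{Ey}. So $(\theta-\theta(e))\chi$ is within $\delta$, in $A(H)$, of a function vanishing near $e$. Multiplying by $\varphi$ gives the claim.

(2) Put $\theta_k(h)=\kappa(h^{-1}k)-\kappa(k)$. Then $\theta_k(e)=0$ and $\norm{\theta_k}_B\le2\norm\kappa_A$. For $\varphi$ supported in a fixed compact neighbourhood of $e$, the product $\theta_k\varphi$ vanishes for $k$ outside a fixed compact set. By (1) and dominated convergence,
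\begin{equation}\label{eq:theta}
\int_H\norm{\theta_k\varphi}_A\dd k\to0\quad\text{as $\supp\varphi$ shrinks to $\{e\}$.}
\end{equation}
Now (2) follows from the identity
\[
y\beta_\kappa(a)-\beta_\kappa(a)y=\int_H\beta_k(a)\,T_{\theta_k\varphi}(x)\dd k.
\]
This identity is immediate for $x=\lambda_h$, and it extends by normality and density.

(3) The functions $\psi'(g)=\int\psi(gk)\kappa'(k)\dd k$ converge to $\psi$ in $A(H)$ when the density $\kappa'\in A(H)\cap C_c(H)$ concentrates at $e$. So it suffices to treat such a $\psi'$. Define $\theta_k$ from $\kappa'$. Then $\psi'(gh)-\psi'(g)=\int\psi(gk)\theta_k(h)\dd k$, and consequently
\[
T_{\psi'}(ay)-T_{\psi'}(a)y=\int_HT_{\psi(\cdot\,k)}(a)\,T_{\theta_k\varphi}(x)\dd k.
\]
Since $\norm{\psi(\cdot\,k)}_A=\norm\psi_A$, we conclude again by \eqref{eq:theta}.
\end{proof}

\subsection{An almost equivariant partition of unity}
For $\varphi\in\PP$ and $\gamma\in\Gamma$ write
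\[
T_{\varphi,\gamma}(x)=\lambda_\gamma T_\varphi(\lambda_\gamma^*x).
\]
This is the multiplier with symbol $\varphi(\gamma^{-1}\cdot)$.

\begin{lemma}\label{lem:partition}
Let $K\subset\Gamma$ be finite and $\varepsilon>0$. There is a finite set $F\subset\Gamma$ with the following property. For every neighbourhood $U$ of $e$ there are $\psi,\varphi'\in\PP$ supported in $U$, and positive invertible $a_s\in\LL$ $(s\in F)$ with $\sum_sa_s=1$, such that the elements $\eta_s=T_\psi(a_s)$ satisfy
\[
\Big\|\sum_{t\in\Gamma}\eta_{\gamma t}^{1/2}\,T_{\varphi',\gamma}(x)\,\eta_t^{1/2}-T_{\varphi',\gamma}(x)\Big\|_p\le\varepsilon\norm x_p\qquad(\gamma\in K).
\]
Here $\eta_s=0$ for $s\notin F$.
\end{lemma}

\begin{proof}
The action of $\Gamma$ on $Z=H/P$ is topologically amenable \cite[Theorem 5.4.1]{BO}. Hence there are a finite set $F$ and functions $\xi_s\in C(Z)$, strictly positive for $s\in F$ and zero for $s\notin F$, with
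\begin{equation}\label{eq:amen}
\sum_s\xi_s=1,\qquad\sum_t|\xi_{\gamma t}(\gamma z)-\xi_t(z)|\le\varepsilon\qquad(z\in Z,\ \gamma\in K).
\end{equation}
(Strict positivity is obtained by mixing in a small multiple of the uniform measure on $F$.)

Let $C(Z)$ act on $L_2(H)$ by multiplication. Compose this representation with a conditional expectation from $\mathcal B(L_2(H))$ onto $\LL$. We obtain a unital positive map $E:C(Z)\to\LL$. Since the expectation is $\LL$-bimodular,
\[
\beta_h(Ef)=E(h\cdot f),\qquad\text{where }(h\cdot f)(z)=f(h^{-1}z).
\]
Put $a_s=E\xi_s$.

\emph{Step 1: localization.} Choose probability densities $\kappa_n\in A(H)\cap C_c(H)$ with supports shrinking to $\{e\}$. Choose compact neighbourhoods $V_n$ shrinking to $\{e\}$ for which Lemma~\ref{lem:thin}(2) holds with $\kappa=\kappa_n$ and $\delta=1/n$. Let $K'=K^{-1}\cup\{e\}$. Let $\chi_n\in\PP$ be given by Lemma~\ref{lem:flat} for $C=K'\supp\kappa_n$, $U=V_n$ and $\delta=1/n$. Define
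\[
\psi_n=\int\kappa_n(k)\chi_n^k\dd k\in\PP,\qquad\Lambda_n=T_{\psi_n}\circ E.
\]
For $h\in K'$ we have $\psi_n^h=\int\kappa_n(k)\chi_n^{hk}\dd k$. Therefore
\begin{equation}\label{eq:psin}
\supp\psi_n^h\subset V_n,\qquad\norm{\psi_n^h-\psi_n}_\infty\le2/n,\qquad\beta_h\Lambda_n(f)=T_{\psi_n^h}(E(h\cdot f)).
\end{equation}

Fix $f\in C(Z)$. We have $\beta_{\kappa_n}(T_{\chi_n}Ef)=\int\kappa_n(k)T_{\chi_n^k}(E(k\cdot f))\dd k$. This differs from $\Lambda_n(f)$ by at most $\sup_{k\in\supp\kappa_n}\norm{k\cdot f-f}_\infty$, which tends to $0$. By the choice of $V_n$, it follows that
\begin{equation}\label{eq:comm}
\norm{[\Lambda_n(f),T_\varphi x]}_q\le o(1)\norm x_q,
\end{equation}
uniformly in $q$ and in $\varphi\in\PP$ supported in $V_n$.

Finally, choose $\varphi_n'\in\PP$ supported in $V_n$ so that Lemma~\ref{lem:thin}(3) holds with $\varphi=\varphi_n'$ and $\delta=1/n$ for each of the functions $\psi_n^h-\psi_n$, $h\in K'$. We will show that $\psi=\psi_n$ and $\varphi'=\varphi_n'$ work for large $n$. It is enough to treat a fixed $\gamma\in K$. Put $h=\gamma^{-1}$.

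\emph{Step 2: a commutative algebra.} In the $C^*$-algebra $\ell_\infty(\LL)/c_0(\LL)$, let $\Lambda(f)$ be the class of $(\Lambda_n(f))_n$, and let $\Lambda'(f)$ be the class of $(\beta_h\Lambda_n(f))_n$. By \eqref{eq:psin} and by \eqref{eq:comm} with $q=\infty$, each $\Lambda(f)$ commutes with each $\Lambda(f')$ and each $\Lambda'(f')$. Conjugating by $\lambda_h$, we see that the $\Lambda'(f)$ also commute with each other. So these elements generate a commutative unital $C^*$-algebra $\mathcal C$.

For $b=[(b_n)]\in\mathcal C$ define
\[
\nu(b)=\limsup_n\norm{x\mapsto b_nT_{\varphi_n'}x}_{\cb(L_p)}.
\]
This is a seminorm with $\nu(1)\le1$ and $\nu(ab)\le\norm a\nu(b)$. Hence $\mathcal J=\{b:\nu(b)=0\}$ is a closed ideal of $\mathcal C$, and $\nu(b)\le\norm{b}_{\mathcal C/\mathcal J}$.

We claim that
\begin{equation}\label{eq:equiv}
\Lambda'(f)-\Lambda(h\cdot f)\in\mathcal J\qquad(f\in C(Z)).
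\end{equation}
By \eqref{eq:psin}, this difference is represented by $T_{\psi_n^h-\psi_n}(a)$ with $a=E(h\cdot f)$. The choice of $\varphi_n'$ gives
\[
\norm{T_{\psi_n^h-\psi_n}(a)\,T_{\varphi_n'}x}_p\le\big(\norm{\psi_n^h-\psi_n}_{\F_p(H)}+1/n\big)\norm a\norm x_p.
\]
The factor in parentheses tends to $0$ by \eqref{eq:interp} and \eqref{eq:psin}. This proves \eqref{eq:equiv}.

\emph{Step 3: conclusion.} Let $c=\sum_t\Lambda'(\xi_{\gamma t})^{1/2}\Lambda(\xi_t)^{1/2}\in\mathcal C$, and let $\omega$ be a character of $\mathcal C/\mathcal J$. The state $\omega\circ\Lambda$ on $C(Z)$ is a probability measure $\varrho$. By \eqref{eq:equiv}, we have $\omega(c)=\sum_t\sqrt{\pi_t\pi_t'}$, where
\[
\pi_t=\int\xi_{\gamma t}(\gamma z)\dd\varrho(z),\qquad\pi_t'=\int\xi_t(z)\dd\varrho(z).
\]
By \eqref{eq:amen}, these are probability vectors at $\ell_1$-distance at most $\varepsilon$. So $1-\varepsilon/2\le\omega(c)\le1$ for every $\omega$, and hence $\nu(c-1)\le\varepsilon/2$.

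Put $\eta_{s,n}=\Lambda_n(\xi_s)$ and $y=T_{\varphi_n'}(\lambda_\gamma^*x)$. Approximating the square root by polynomials in \eqref{eq:comm}, we get $\norm{[\eta_{t,n}^{1/2},y]}_p\le o(1)\norm x_p$. Thus, up to an error $o(1)\norm x_p$ in $L_p$,
\[
\sum_t\eta_{\gamma t,n}^{1/2}\,\lambda_\gamma y\,\eta_{t,n}^{1/2}\approx\lambda_\gamma\Big(\sum_t\beta_h(\eta_{\gamma t,n})^{1/2}\eta_{t,n}^{1/2}\Big)y.
\]
The sequence in parentheses represents $c$. Since $\nu(c-1)\le\varepsilon/2$, the right-hand side is within $(\varepsilon/2+o(1))\norm x_p$ of $\lambda_\gamma y=T_{\varphi_n',\gamma}(x)$.
\end{proof}

\subsection{Factorization through a Schur multiplier}

\begin{proposition}\label{prop:factor}
Let $m:\Gamma\to\mathbb C$ be finitely supported, let $\varepsilon>0$, and let $U$ be a neighbourhood of $e$ with $U\cap\Gamma=\{e\}$. There are $\varphi,\varphi'\in\PP$ supported in $U$ such that, for all $x$,
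\begin{multline*}
\Big\|\sum_\gamma m(\gamma)T_{\varphi,\gamma}^2(x)\Big\|_p\le(1+\varepsilon)\norm m_{\HS_p(\Gamma)}\norm x_p\\
+2\sum_\gamma|m(\gamma)|\Big(\varepsilon\norm x_p+\norm{(T_\varphi-T_{\varphi'})(\lambda_\gamma^*x)}_p\Big).
\end{multline*}
\end{proposition}

\begin{proof}
Let $F$ be given by Lemma~\ref{lem:partition} for $K=\supp m$ and $\varepsilon$. By Lemma~\ref{lem:flat} and \eqref{eq:interp}, we can choose $\varphi\in\PP$ supported in $U$ with $\norm{\varphi^t-\varphi}_{\F_p(H)}\le\varepsilon/(2|F|)$ for $t\in F$. For $s,t\in F$ put
\[
\Phi_{s,t}(x)=\lambda_sT_\varphi(\lambda_s^*x\lambda_t)\lambda_t^*.
\]
This multiplier has the real symbol $g\mapsto\varphi(s^{-1}gt)$. If $s=\gamma t$, the symbol is $\varphi^t(\gamma^{-1}\cdot)$, so
\begin{equation}\label{eq:toeplitz}
\norm{\Phi_{\gamma t,t}-T_{\varphi,\gamma}}_{\cb(L_p)}\le\frac{\varepsilon}{2|F|}.
\end{equation}
Next apply Lemma~\ref{lem:partition} with a neighbourhood contained in $U$ and so small that $\norm{(\varphi^s-1)\psi}_A\le\varepsilon/|F|$ for all $s\in F$. This is possible by Lemma~\ref{lem:thin}(1). We obtain $\varphi'$ and positive invertible $\eta_s$ with
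\begin{equation}\label{eq:endpoint}
\sum_{s\in F}\eta_s=1,\qquad\Big\|\sum_{s\in F}\Phi_{s,s}(\eta_s)\Big\|\le1+\varepsilon.
\end{equation}

For $1\le q\le\infty$ define $A_q:L_q(\LL)\to L_q(\Mat_F\otimes\LL)$ by
\[
A_q(x)=\big[\eta_s^{1/(2q)}\,\Phi_{s,t}(x)\,\eta_t^{1/(2q)}\big]_{s,t\in F}.
\]
The map $A_\infty$ is completely positive, because it is the composition of $x\mapsto[\lambda_s^*x\lambda_t]$, of $\id\otimes T_\varphi$, and of conjugation by the diagonal unitary $(\lambda_s)_s$. It is unital, because $\varphi(s^{-1}t)=\delta_{s,t}$. The adjoint of $A_1$ is completely positive and maps $1$ to $\sum_s\Phi_{s,s}(\eta_s)$. Apply Stein interpolation to the family $[\eta_s^{z/2}\Phi_{s,t}(x)\eta_t^{z/2}]$. With \eqref{eq:endpoint}, it gives
\[
\norm{A_q}_{\cb}\le(1+\varepsilon)^{1/q}.
\]

Let $S$ be the Schur multiplier on $\Mat_F$ with symbol $m(st^{-1})$, and put $R=A_{p'}^*(S\otimes\id)A_p$. Since $\LL$ is injective, \eqref{eq:Junge} yields
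\[
\norm R_{\cb}\le(1+\varepsilon)\norm m_{\HS_p(\Gamma)}.
\]
Explicitly,
\[
R(x)=\sum_{s,t\in F}m(st^{-1})\,\Phi_{s,t}\big(\eta_s^{1/2}\Phi_{s,t}(x)\eta_t^{1/2}\big).
\]
Write $C_\gamma(y)=\sum_t\eta_{\gamma t}^{1/2}y\eta_t^{1/2}$. Since $\sum_s\eta_s=1$, both $C_\gamma$ and its adjoint are complete contractions on $\LL$. So $C_\gamma$ is a complete contraction on $L_p$. By \eqref{eq:toeplitz},
\[
\Big\|R(x)-\sum_\gamma m(\gamma)T_{\varphi,\gamma}C_\gamma T_{\varphi,\gamma}(x)\Big\|_p\le\varepsilon\sum_\gamma|m(\gamma)|\,\norm x_p.
\]
By Lemma~\ref{lem:partition}, for $\gamma\in\supp m$,
\[
\norm{(C_\gamma-\id)T_{\varphi,\gamma}(x)}_p\le\varepsilon\norm x_p+2\norm{T_{\varphi,\gamma}(x)-T_{\varphi',\gamma}(x)}_p.
\]
The last two estimates and the bound on $R$ prove the proposition.
\end{proof}

The term involving $T_\varphi-T_{\varphi'}$ need not be small. We remove it by averaging over many scales.

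\begin{proof}[Proof of Theorem~\ref{thm:ext}]
The inequality ``$\ge$'' is \eqref{eq:FS}. For the converse, fix $\varepsilon>0$, an integer $N$, and a neighbourhood $U_1$ of $e$ with $U_1\cap\Gamma=\{e\}$. For $j=1,\dots,N$, let $\varphi_j,\varphi_j'$ be given by Proposition~\ref{prop:factor} for $U_j$, and set
\[
U_{j+1}=U_j\cap\{|\varphi_j-\varphi_j'|\le1/N\}.
\]
This is again a neighbourhood of $e$. For $g\in U_1$, consideration of the last $j$ with $g\in U_j$ shows that $\sum_j|\varphi_j(g)-\varphi_j'(g)|\le2$.

Give $\{1,\dots,N\}$ the uniform probability measure, and consider the map
\[
y\longmapsto\big((T_{\varphi_j}-T_{\varphi_j'})y\big)_{j\le N}.
\]
It has norm at most $2$ on $L_1$ and on $L_\infty$. By Plancherel's theorem it has norm at most $(2/N)^{1/2}$ on $L_2$. By interpolation and H\"older's inequality,
\[
\frac1N\sum_{j=1}^N\norm{(T_{\varphi_j}-T_{\varphi_j'})y}_p\le2N^{-\vartheta/2}\norm y_p,
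\]
with $\vartheta>0$ as in \eqref{eq:interp}. Now define
\[
m'(g)=\sum_\gamma m(\gamma)\,\frac1N\sum_{j=1}^N\varphi_j(\gamma^{-1}g)^2.
\]
Then $m'\in C_c(H)$ and $m'|_\Gamma=m$. Averaging the estimate of Proposition~\ref{prop:factor} over $j$ gives
\[
\norm{m'}_{\F_p(H)}\le(1+\varepsilon)\norm m_{\HS_p(\Gamma)}+2\big(\varepsilon+2N^{-\vartheta/2}\big)\sum_\gamma|m(\gamma)|.
\]
Since $\varepsilon$ and $N$ are arbitrary, the theorem follows.
\end{proof}

\section{Schur multipliers with coefficients and the QWEP condition}\label{sec:QWEP}

In this section we prove Theorem~\ref{thm:QWEP}. For a finite set $I$ and $\psi:I\times I\to\mathbb C$, let $\norm\psi_{p,\MM}$ be the norm of $S_\psi\otimes\id$ on $L_p(\Mat_I\otimes\MM)$. Put $\norm\psi_{p,\cb}=\sup_r\norm\psi_{p,\Mat_r}$. Taking adjoints replaces $p$ by $p'$ and conjugates the symbols. So each assertion of the theorem holds for $p$ if and only if it holds for $p'$, and we assume $p>2$.

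\subsection{Recovering correlations of projections}
The next proof uses the equality case in the norm estimate for the Schur multiplier given by the Fourier matrix. Its last step is an $L_p$-version of the argument that synchronous correlations come from traces \cite{PSSTW}.

\begin{proposition}\label{prop:corr}
Suppose that $\norm\psi_{p,\MM}\le\norm\psi_{p,\cb}$ for all $I$ and $\psi$. Let $P_1,\dots,P_N\in\MM$ be projections. Then there are a QWEP von Neumann algebra $\QQ$ with a faithful normal tracial state $\rho$, and projections $Q_1,\dots,Q_N\in\QQ$, such that $\rho(Q_kQ_l)=\tau(P_kP_l)$ for all $k,l$.
\end{proposition}

\begin{proof}
\emph{Step 1: test matrices.} Let $I=\{1,\dots,N\}\times\{0,1\}$, and put $P_{(k,0)}=P_k$ and $P_{(k,1)}=1-P_k$. Let $\omega=e^{2\pi\mathrm i/N}$. For $i=(k,a)$ and $j=(l,b)$ set $\chi_{ij}=\omega^{kl}$. Consider
\[
x=[\overline{\chi_{ij}}\,P_iP_j]_{i,j\in I},\qquad y=N^{-1}[P_iP_j]_{i,j\in I}.
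\]
Since $\sum_iP_i=N$, the matrix $y$ is a projection of trace one. So $\norm y_{p'}=1$. The rectangular matrix $V=[\delta_{kl}P_{(k,a)}]_{(k,a),l}$ is an isometry, and $x=V([\omega^{-kl}]\otimes1)V^*$. So $\norm x_p=N^{1/2+1/p}$. Put
\[
u_{ij}=\tau(x_{ij}y_{ji})=N^{-1}\overline{\chi_{ij}}\,\tau(P_iP_j).
\]

\emph{Step 2: passing to an ultrapower.} Let $\mathcal H=\mathbb C^I\otimes\ell_2$, and let $e_i=e_{ii}\otimes1$. Let $\mathcal G$ be the set of matrices $(\operatorname{Tr}(e_ix'e_jy'))_{i,j}$, where $x'\in S_p(\mathcal H)$ and $y'\in S_{p'}(\mathcal H)$ satisfy $\norm{x'}_p\le N^{1/2+1/p}$ and $\norm{y'}_{p'}\le1$. This set is balanced. It is also convex, as one sees by forming $t^{1/p}x_1'\oplus(1-t)^{1/p}x_2'$ and $t^{1/p'}y_1'\oplus(1-t)^{1/p'}y_2'$. For every $\psi$, the hypothesis gives
\[
\Big|\sum_{i,j}\psi_{ij}u_{ij}\Big|\le N^{1/2+1/p}\norm\psi_{p,\cb}=\sup_{u'\in\mathcal G}\Big|\sum_{i,j}\psi_{ij}u'_{ij}\Big|.
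\]
By the Hahn--Banach theorem, $u$ lies in the closure of $\mathcal G$.

Fix a free ultrafilter on $\mathbb N$. By Raynaud's theorem \cite{Ra}, the ultrapowers of the spaces $S_q(\mathcal H)$ are the Haagerup $L_q$-spaces of a von Neumann algebra $\NN$. The $C^*$-ultrapower of $\mathcal B(\mathcal H)$ is weak* dense in $\NN$, and the identifications respect products and the trace functional $\tr$. In particular $\NN$ is QWEP. We obtain $x'\in L_p(\NN)$ and $y'\in L_{p'}(\NN)$ with
\[
\norm{x'}_p\le N^{1/2+1/p},\qquad\norm{y'}_{p'}\le1,\qquad\tr(e_ix'e_jy')=u_{ij}.
\]

\emph{Step 3: the equality case.} Put $E_k=e_{(k,0)}+e_{(k,1)}$ and $z=\sum_{k,l}\omega^{kl}E_kx'E_l$. Then
\begin{equation}\label{eq:gram}
\tr(e_ize_jy')=N^{-1}\tau(P_iP_j),\qquad\text{and hence}\qquad\tr(zy')=N.
\end{equation}
The element $E_kz$ is $E_kx'$ multiplied on the right by a unitary. Using the triangle inequality in $L_{p/2}$, then H\"older's inequality, and then \eqref{eq:McCarthy}, we get
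\begin{align*}
N^2\le\norm z_p^2=\Big\|\sum_kz^*E_kz\Big\|_{p/2}&\le\sum_k\norm{E_kz}_p^2=\sum_k\norm{E_kx'}_p^2\\
&\le N^{1-2/p}\Big(\sum_k\norm{E_kx'}_p^p\Big)^{2/p}\le N^{1-2/p}\norm{x'}_p^2\le N^2.
\end{align*}
So equality holds throughout. Equality in H\"older's inequality shows that the elements $z^*E_kz$ have the same norm. Strict convexity of $L_{p/2}$ then shows that they are equal. The same argument applies to columns. Thus
\begin{equation}\label{eq:rows}
z^*E_kz=z^*z/N,\qquad zE_kz^*=zz^*/N\qquad(1\le k\le N).
\end{equation}

Write the polar decomposition as $z=Nwd$, where $d\ge0$ and $\norm d_p=1$. Let $s=w^*w$ be the support of $d$. Since $y'$ norms $z$, we have $y'=d^{p-1}w^*$. The identities \eqref{eq:rows} become $w^*E_kw=s/N$ and $sE_ks=s/N$. Hence the positive elements $A_i=Nw^*e_iw$ and $B_i=Nse_is$ of $s\NN s$ satisfy
\[
A_{(k,0)}+A_{(k,1)}=B_{(k,0)}+B_{(k,1)}=s.
\]
In terms of these elements, \eqref{eq:gram} reads
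\begin{equation}\label{eq:gram2}
\tr(A_i\,d\,B_j\,d^{p-1})=\tau(P_iP_j).
\end{equation}

\emph{Step 4: the centralizer.} Fix $k$. The elements $A=A_{(k,0)}-A_{(k,1)}$ and $B=B_{(k,0)}-B_{(k,1)}$ are self-adjoint contractions. By \eqref{eq:gram2},
\[
\tr(AdB\,d^{p-1})=\tau((2P_k-1)^2)=1.
\]
As $\norm{AdB}_p\le1$, strict convexity of $L_p$ forces $AdB=d$. Then $\norm{Ad}_p=1$, so $dA^2d\le d^2$ and the two sides have the same norm in $L_{p/2}$. By \eqref{eq:McCarthy} they are equal, and therefore $A^2=s$. Likewise $B^2=s$. It follows that $Ad=dB$, and then $Ad^2A=dB^2d=d^2$. So $A$ commutes with $d$. Finally $dA=Ad=dB$ gives $A=B$.

We have shown that $Q_k=A_{(k,0)}=B_{(k,0)}$ is a projection commuting with $d$. It therefore lies in the centralizer $\QQ$ of the faithful normal state $\rho=\tr(d^p\,\cdot\,)$ on $s\NN s$. This centralizer is the range of a conditional expectation, so it is QWEP, and $\rho$ is a trace on it. By \eqref{eq:gram2}, $\rho(Q_kQ_l)=\tau(P_kP_l)$.
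\end{proof}

\subsection{From Schur multipliers to multipliers on the circle}
The following Hankel-type construction is close to those of Harcharras \cite{Har}. We include a proof because we need arbitrary coefficient algebras.

\begin{lemma}\label{lem:Hankel}
For every $\psi:I\times I\to\mathbb C$ there is a finitely supported $m:\Z\to\mathbb C$ with $\norm m_{\F_p(\Z)}\le C_p\norm\psi_{p,\cb}$ such that, for every tracial algebra $\MM$, the norm of $T_m$ on $L_p(\T;L_p(\Mat_I\otimes\MM))$ is at least $\norm\psi_{p,\MM}$. The constant $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
For a family $f=(f_{ij})$ in $S_p$, let $\mathsf N(f)$ be the largest of the $S_p$-norms of four arrays: the row of all the $f_{ij}$, the column of all the $f_{ij}$, the matrix $[f_{ij}]_{i,j}$, and the matrix $[f_{ij}]_{j,i}$. Two applications of the noncommutative Khintchine inequality \cite{LP,PX} give
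\[
\Big\|\sum_{i,j}f_{ij}z_iw_j\Big\|_{L_p(\T^I\times\T^I;S_p)}\le C_p\mathsf N(f).
\]

Let the integers $r_i,c_j$ $(i,j\in I)$ enumerate $L,L^2,\dots,L^{2|I|}$, where $L\ge2$. The sums $r_i+c_j$ are distinct. As $L\to\infty$, the law of $(z^{r_i},z^{c_j})_{i,j}$ for $z\in\T$ converges to Haar measure on $\T^I\times\T^I$. The functions $\norm{\sum f_{ij}z_iw_j}_p^p$ with $\max\norm{f_{ij}}_p=1$ are uniformly bounded and equicontinuous, and their integrals are at least $1$. So for $L$ large, and for all $f$,
\[
\Big\|\sum_{i,j}f_{ij}z^{r_i+c_j}\Big\|_{L_p(\T;S_p)}\le2C_p\mathsf N(f).
\]

Put $m(r_i+c_j)=\psi_{ij}$, and $m=0$ elsewhere. For $g\in L_p(\T;S_p)$ let $f_{ij}=\widehat g(r_i+c_j)$. Then $\mathsf N(f)\le\norm g_p$, by interpolation between two cases. For $p=2$ this is Bessel's inequality. For $p=\infty$, each of the four arrays is a compression of multiplication by $g$ on $L_2(\T;\ell_2)$. Moreover $\mathsf N((\psi_{ij}f_{ij}))\le\norm\psi_{p,\cb}\mathsf N(f)$, since $\norm\psi_{p,\cb}$ dominates $\norm\psi_\infty$ and is unchanged by transposing $\psi$. This proves the upper bound.

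For the lower bound, test $T_m$ on $g(z)=[x_{ij}z^{r_i+c_j}]$. This function is obtained from $[x_{ij}]$ by multiplying by diagonal unitaries, and $T_mg$ is obtained from $[\psi_{ij}x_{ij}]$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QWEP}]
If $\MM$ is QWEP, so is $\MM^{\otimes\infty}$. Thus (1) implies (2) and (3) by \eqref{eq:Junge}.

Assume (2). We argue as Kirchberg \cite{Ki} does for unitary correlations. Apply Proposition~\ref{prop:corr} to every finite set of projections of $\MM$, and take a tracial ultraproduct along a cofinal ultrafilter. We get a QWEP tracial algebra $(\QQ,\rho)$ and a map $\theta$ from the projections of $\MM$ to those of $\QQ$ with
\[
\rho(\theta(P)\theta(P'))=\tau(PP').
\]
Hence $\theta$ extends to a linear isometry $L_2(\MM)\to L_2(\QQ)$. It satisfies $\theta(1)=1$, and it preserves orthogonality of projections. So $\theta(h^2)=\theta(h)^2$ and $\norm{\theta(h)}\le\norm h$ for self-adjoint $h$ with finite spectrum. By norm density the same holds for all self-adjoint $h\in\MM$. Thus $\theta$ is a trace-preserving Jordan $*$-homomorphism on $\MM$.

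By \cite{St}, there is a projection $c\in\QQ$ commuting with $\theta(\MM)$ such that $c\,\theta$ is multiplicative and $(1-c)\theta$ is antimultiplicative. So $\MM$ embeds, preserving the trace, into the QWEP algebra
\[
c\QQ c\oplus\big((1-c)\QQ(1-c)\big)^{\mathrm{op}}.
\]
Its image is the range of a conditional expectation. This proves (1).

Finally, assume (3) and suppose that $\MM$ is not QWEP. By the closed graph theorem, there is $C$ such that the norm of $T_m$ on $L_p(\T;L_p(\MM^{\otimes\infty}))$ is at most $C\norm m_{\F_p(\Z)}$ for all $m$. Since (2) fails, there is $\psi$ with $\norm\psi_{p,\cb}=1$ and $t=\norm\psi_{p,\MM}>1$. Its tensor powers satisfy
\[
\norm{\psi^{\otimes k}}_{p,\cb}\le1,\qquad\norm{\psi^{\otimes k}}_{p,\MM^{\otimes k}}\ge t^k.
\]
The first bound follows by composing amplifications, and the second by testing on elementary tensors.

The algebra $\MM$ is not injective, so it has a summand of type $\mathrm{II}_1$. It therefore contains possibly non-unital copies of all matrix algebras. Hence $\Mat_{I^k}\otimes\MM^{\otimes k}$ embeds into $\MM^{\otimes\infty}$, with the trace preserved up to a scalar. Lemma~\ref{lem:Hankel} now gives $t^k\le CC_p$ for all $k$, a contradiction.
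\end{proof}

\section{Applications}

\subsection{De Leeuw's restriction problem}

\begin{proof}[Proof of Corollary~\ref{cor:deLeeuw}]
Part (1) follows from \eqref{eq:FS} and \cite{NR}.

For (2), note that the kernel of the adjoint representation of $H$ is central. So $\operatorname{Ad}(\Gamma)$ is a non-amenable linear group in characteristic zero. By the Tits alternative \cite{Ti} it contains a copy of $\mathbb F_2$, which lifts to $\Gamma$. Apply Theorem~\ref{thm:ext} to this discrete subgroup $\mathbb F_2\subset H$ and to the symbols $a_N$ of \eqref{eq:free}. We obtain $m_N\in C_c(H)$ with
\[
m_N|_{\mathbb F_2}=a_N,\qquad\sup_N\norm{m_N}_{\F_p(H)}<\infty.
\]
Since $L_p(\LL(\mathbb F_2))\subset L_p(\LL(\Gamma))$ isometrically, the norm of $T_{m_N|_\Gamma}$ on $L_p(\LL(\Gamma))$ is at least $c_pN^{|1-2/p|}$ for large $N$.

The symbols $m\in C_0(H)$ with $\norm m_{\F_p(H)}<\infty$ form a Banach space whose norm dominates the supremum norm. If $T_{m|_\Gamma}$ were bounded for each of them, the map $m\mapsto T_{m|_\Gamma}$ would be bounded, by the closed graph theorem. The sequence $(m_N)$ shows that it is not.
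\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Suppose that $H$ is amenable. Choose probability densities $r_n\in C_c(H)$ with $\norm{r_n(h^{-1}\cdot)-r_n}_1\to0$ for all $h$. Choose probability densities $f_n$ with supports so small that the supports of $g_n=\int r_n(k)f_n^k\dd k$ shrink to $\{e\}$. Then
\[
\norm{g_n^h-g_n}_1\le\norm{r_n(h^{-1}\cdot)-r_n}_1.
\]
So the vectors $\zeta_n=g_n^{1/2}$ show that $H$ has SAIN, and Theorem~\ref{thm:SAIN} applies.

If $H$ is not amenable, it contains a discrete copy of $\mathbb F_2$ \cite[Theorem 3.8]{Pat}. Take $G=\mathbb F_2$, let $X$ be a point, and let $\alpha$ be the inclusion. The algebra $\LL(\mathbb F_2)$ is QWEP, and Corollary~\ref{cor:deLeeuw}(2) provides $m$ with $\norm m_{\F_p(H)}<\infty$ and $\norm{\widetilde m}_{\F_p(G)}=\infty$.
\end{proof}

\subsection{Non-hyperlinear groups}

\begin{proof}[Proof of Corollary~\ref{cor:hyperlinear}]
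We have $\LL(G)=\LL(\Gamma)^{\otimes\infty}\vt L_\infty(\T)$ and $T_{\widetilde m}=\id\otimes T_m$. If $\Gamma$ is hyperlinear, then \eqref{eq:T} follows from \eqref{eq:Junge}. Otherwise $\LL(\Gamma)$ is not QWEP, so assertion (3) of Theorem~\ref{thm:QWEP} fails for $\MM=\LL(\Gamma)$.
\end{proof}

\subsection{Noncommutative Jodeit theorem}

\begin{proof}[Proof of Proposition~\ref{prop:Jodeit}]
We use the description of $\LL(G)$ underlying Haagerup's argument \cite{Ha}. Normalize Haar measure so that $(x,\gamma)\mapsto\sigma(x)\gamma$ identifies $L_2(G)$ with $L_2(X,\mu)\otimes\ell_2(\Gamma)$. Since $\LL(G)$ commutes with right translations by $\Gamma$, we get an inclusion
\[
j:\LL(G)\to\mathcal B(L_2(X))\vt\LL(\Gamma).
\]
The operator $j(\lambda(f))$ has the $\LL(\Gamma)$-valued kernel $\sum_\gamma f(\sigma(x')\gamma\sigma(x)^{-1})\lambda_\gamma$, indexed by $(x',x)$. For fixed $x$, substitute $g=\sigma(x')\gamma\sigma(x)^{-1}$. This substitution preserves measure, and it gives $x'=gx$ and $\gamma=\alpha(g,x)$. Hence, for the trace $\operatorname{Tr}\otimes\tau$,
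\[
\big\langle(\id\otimes T_m)j(\lambda(f)),j(\lambda(f'))\big\rangle=\int_G\widetilde m(g)f(g)\overline{f'(g)}\dd g.
\]
Taking $m=1$ shows that $j$ is isometric on $L_2$. As in Lemma~\ref{lem:J}, it follows that $j$ is completely contractive on every $L_q$. The identity above says that $T_{\widetilde m}=j^*(\id\otimes T_m)j$. The coefficient algebra is now $\mathcal B(L_2(X))$, so $\norm{\id\otimes T_m}_{\cb}\le\norm m_{\F_p(\Gamma)}$ by the definition of the completely bounded norm.
\end{proof}

\end{document}
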